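\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}

\begin{document}

\title{Logarithmic Approximations for Treedepth, Pathwidth,\\ Cutwidth, and Register Sufficiency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give deterministic $O(\log n)$-approximation algorithms for treedepth, cycle rank, register sufficiency, and the undirected and directed versions of cutwidth and pathwidth. The best previous ratios known to us are $\log n\cdot2^{O(\sqrt{\log\log n})}$ for undirected cutwidth and pathwidth, due to Bansal, Katzelnick, and Schwartz (FOCS 2024), and $O(\log^{3/2}n)$ for the other problems.
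\end{abstract}

\section{Introduction}
This paper is about computing a \emph{nested dissection} of a directed graph $G$ with edge costs: split the vertices into a left and a right part, pay for the edges that lead from left to right, and recurse on both parts until only single vertices remain. The goal is to minimize the \emph{height}, which is the largest total payment along a branch of the recursion. The natural benchmark is the \emph{separator number} $s(G)$. This is the least $s\ge0$ such that every strongly connected induced subgraph $G[U]$ with $|U|\ge2$ has an edge set of cost at most $s$ whose deletion leaves strongly connected components of at most $\frac23|U|$ vertices. Recursing on optimal separators gives height $O(s(G)\log n)$, but optimal separators are NP-hard to find.

Nested dissection originates in sparse Gaussian elimination~\cite{Geo73}, and it has long been the standard way to approximate layout parameters with a min-max objective. With the separators of Leighton and Rao, it gives ratio $O(\log^2n)$ for cutwidth~\cite{LR99}, register sufficiency~\cite{KARR90}, and pathwidth and treedepth~\cite{BGHK95}. Separators based on semidefinite programming~\cite{ARV09,ACMM05,FHL08} lowered these ratios to $O(\log^{3/2}n)$, a bound that also holds for cycle rank~\cite{Gru12} and directed pathwidth~\cite{KKK15}. Each of these ratios is a product of two losses, one for the depth of the recursion and one for approximating a single separator. For min-\emph{sum} objectives, the two losses were merged long ago by means of spreading metrics~\cite{ENRS00,RR04}. For min-max objectives, this was nearly achieved by Bansal, Katzelnick, and Schwartz~\cite{BKS24}, who obtained ratio $\log n\cdot2^{O(\sqrt{\log\log n})}$ for undirected cutwidth and pathwidth. For treedepth and for the directed problems, we know of no general bound better than $O(\log^{3/2}n)$. (Better ratios for treedepth and pathwidth are known when the treewidth is very small~\cite{CNP21,GJNW23}.)

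We show that the second loss can be removed entirely, even in directed graphs. Up to a constant factor, the height guaranteed by optimal separators is attainable in polynomial time.
\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given a directed graph $G$ on $n$ vertices with positive integral edge costs, computes a nested dissection of height $O(s(G)\log n)$.
\end{theorem}
\begin{theorem}\label{thm:apps}
Treedepth, cycle rank, register sufficiency, undirected and directed cutwidth, and undirected and directed pathwidth all have deterministic polynomial-time $O(\log n)$-approximation algorithms. Moreover, for an undirected graph of treewidth $t$, an elimination forest of height $O((t+1)\log n)$ can be computed in polynomial time.
\end{theorem}
The bound of Theorem~\ref{thm:main} is tight for a path, which has separator number $1$ and needs height $\Omega(\log n)$. We do not claim that the ratios in Theorem~\ref{thm:apps} are optimal. The hardness results that we know of exclude only constant ratios, under the Small Set Expansion hypothesis~\cite{WAPL14}.

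\subsection{Preliminaries}
Let $G=(V,E,w)$ be a loopless directed graph whose edge costs are positive integers written in binary. An undirected edge stands for two opposite directed edges. We write $G[X]$ for the subgraph induced by $X$, $E[X]$ for its edge set, and $w(A,B)$ for the total cost of the edges from $A$ to $B$. The symbol $\lg$ denotes the binary logarithm.

A \emph{dissection} of $X\subseteq V$ is a binary tree whose nodes are non-empty subsets of $X$. The root is $X$, and every internal node is partitioned into a left child $A$ and a right child $B$. Such a node \emph{pays for} the edges from $A$ to $B$, and its cost is $w(A,B)$. The leaves are called \emph{pieces}. The \emph{depth} of a piece is the total cost of its proper ancestors, and the \emph{height} is the maximum depth. If we replace a piece by a dissection of that piece, then depths add. A \emph{nested dissection} is a dissection of $V$ into singletons.

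Sections~\ref{sec:main} to~\ref{sec:scale} work inside a set $U$ of $N\ge2$ vertices such that $G[U]$ is strongly connected. The set comes with rational edge lengths $\ell(e)\ge0$, rational vertex volumes $\vol(v)$, and a number $\La$ such that
\begin{equation}\label{eq:vol}
\vol(U)=1,\qquad \vol(v)\ge\frac1{2N}\ \text{ for all }v\in U,\qquad \sum_{e\in E[X]}w(e)\ell(e)\le\La\vol(X)\ \text{ for all }X\subseteq U,
\end{equation}
where $\vol(X)=\sum_{v\in X}\vol(v)$. We obtain these data from a linear program in Section~\ref{sec:scale}. The distance $d(u,v)$ is always measured in $G[U]$ with lengths $\ell$, even while we work on a subset of $U$. The \emph{weak diameter} of $X$ is $\max_{u,v\in X}d(u,v)$. We use the out-ball $B^+(t,r)=\{v\in U:d(t,v)\le r\}$, the in-ball $B^-(t,r)=\{v\in U:d(v,t)\le r\}$, and their intersection $B(t,r)$.

An out-ball \emph{cuts} the edges that leave it, and an in-ball \emph{cuts} the edges that enter it. To \emph{peel} a ball $B$ from a set $R$ is to split $R$ into $R\cap B$ and $R\setminus B$, with $R\cap B$ on the left for an out-ball and on the right for an in-ball. If one side is empty, no split is made. The split pays for exactly the edges of $E[R]$ that $B$ cuts. By the triangle inequality, an edge $e=(u,v)$ is cut by $B^+(t,r)$ or by $B^-(t,r)$ only if, respectively,
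\begin{equation}\label{eq:cut}
d(t,u)\le r<d(t,u)+\ell(e)\qquad\text{or}\qquad d(v,t)\le r<d(v,t)+\ell(e).
\end{equation}

\subsection{Our Techniques}
We begin with a spreading linear program in the style of~\cite{ENRS00}. Its value is at most $s(G)$, and under its lengths every set of small weak diameter misses a constant fraction of $U$. We then dissect $U$ so that each piece $Y$ has depth $O(s(G)\log(N/|Y|))$. These bounds telescope when we recurse on the pieces. The idea of letting each piece pay according to how much it has shrunk comes from~\cite{BKS24}. A black-box low-diameter decomposition does not meet this target, because it may charge a logarithmic factor to a piece that holds half of the vertices.

Our main tool is the ball-cutting scheme from Li's algorithm for directed low-diameter decompositions~\cite{Li25}. We analyze it differently and change it in two ways.

\paragraph{Early pieces pay only for early iterations.}
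In its $i$-th iteration, Li's algorithm picks roughly $2^{2^i}$ centers, draws a single uniform radius, and removes out-balls and in-balls in the random order of Calinescu, Karloff, and Rabani~\cite{CKR04}. The cost of the iteration grows like $2^i$, and only vertices whose balls hold less than a $2^{-2^i}$ fraction of the volume survive it. Li uses this balance to bound the cut probability of each edge. We use it to bound the depth of each piece. A piece removed in iteration $i$ lies below the first $i$ iterations only, so it does not pay for the expensive iterations that follow.

\paragraph{One radius range instead of Seymour's trick.}
To make the pieces of iteration $i$ small, Li gives each iteration its own range of radii, following Seymour~\cite{Sey95} and Bringmann, Fischer, Haeupler, and Latypov~\cite{BFHL25}. The ranges are narrow, which costs a factor of $\log\log n$. It has been suggested that this factor is inherent to directed low-diameter decompositions~\cite{HHWZ25}. We avoid it by letting all iterations share one range. Our pieces are then only guaranteed to have half the volume, as in~\cite{BNW22}, so they may have to be cut again logarithmically many times. This would be expensive for the total cost, but it is harmless for the height. Cutting a piece costs an amount proportional to its volume, so the costs along a branch form a geometric series.

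\paragraph{Looking one scale ahead.}
With a shared range, a piece that has paid a lot need not be small. We only know that its subsets of weak diameter $\De/16$ are small, where $\De$ is the current diameter parameter. As in the analysis of Fakcharoenphol, Rao, and Talwar~\cite{FRT04}, this turns into actual progress one scale later, but solving a new linear program would discard that progress. We therefore try the next scale with the old lengths first. If the trial leaves a large subset intact, then the piece has not overpaid, and we stop. Otherwise the volume is at least squared, which makes the following scale cheap, and we continue.

\section{Main Algorithm}\label{sec:main}

Fix a non-empty set $X\subseteq U$ and a diameter parameter $\De>0$. Call $v\in X$ \emph{out-light} if $\vol(B^+(v,\De/4)\cap X)\le\vol(X)/2$, \emph{in-light} if $\vol(B^-(v,\De/4)\cap X)\le\vol(X)/2$, and \emph{heavy} if it is neither. This section treats the case that $X$ has no heavy vertex, and Section~\ref{sec:heavy} treats the other case.

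For $t\in X$, let $B^*(t,r)$ denote $B^+(t,r)$ if $t$ is out-light and $B^-(t,r)$ otherwise. For $i\ge1$, call $v\in X$ \emph{$i$-dense} if $\vol(B(v,\De/16)\cap X)\ge\vol(X)/2^{2^i}$.

\begin{algo}\label{algo:1}
The input is a set $X$ without heavy vertices and the parameter $\De$. The output is a dissection of $X$.
\begin{enumerate}
\item Set $R=X$ and $L=\lceil\lg\lg(2N)\rceil$.
\item For $i=1,2,\ldots,L$:
 \begin{enumerate}
 \item Greedily choose a maximal set $S_i$ of $i$-dense vertices such that the sets $B(t,\De/16)\cap X$ for $t\in S_i$ are pairwise disjoint.
 \item Draw $r_i$ uniformly from $[\De/8,\De/4]$.
 \item Go through the centers $t\in S_i$ in a uniformly random order. For each $t$, peel $B^*(t,r_i)$ from $R$, declare $R\cap B^*(t,r_i)$ a piece if it is non-empty, and replace $R$ by $R\setminus B^*(t,r_i)$.
 \end{enumerate}
\end{enumerate}
\end{algo}

\begin{remark}
The sets $S_i$ and the balls do not depend on $R$. In particular, a center is used even if it has already left $R$.
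\end{remark}
\begin{remark}
The centers in~\cite{Li25} are sampled at random, with a logarithmic factor of oversampling. That would add $\log\log N$ to the cost of the first iterations, which is why we choose them greedily.
\end{remark}

\begin{lemma}\label{lem:dense}
We have $|S_i|\le2^{2^i}$, and no $i$-dense vertex is in $R$ after iteration $i$. In particular, $R$ is empty at the end.
\end{lemma}
\begin{proof}
The sets $B(t,\De/16)\cap X$ for $t\in S_i$ are disjoint subsets of $X$, each of volume at least $\vol(X)/2^{2^i}$. This bounds $|S_i|$.

Let $v$ be $i$-dense. By maximality, $B(v,\De/16)$ meets $B(t,\De/16)$ for some $t\in S_i$, possibly $t=v$. Both $d(t,v)$ and $d(v,t)$ are then at most $\De/8\le r_i$. Hence $v\in B^*(t,r_i)$, whichever direction this ball has, and $v$ is not in $R$ once $t$ has been processed.

Finally, every vertex of $X$ is $L$-dense, since $\vol(v)\ge1/(2N)\ge\vol(X)/2^{2^L}$ by~\eqref{eq:vol}.
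\end{proof}

\begin{lemma}\label{lem:ckr}
For any set $R$ at the start of iteration $i$, the splits of that iteration have expected total cost at most $24\cdot2^i\cdot\La\vol(X)/\De$. A radius and an order whose cost is within this bound can be found deterministically in polynomial time.
\end{lemma}
\begin{proof}
Fix an edge $e=(u,v)\in E[R]$. Let $t_1,\ldots,t_k$ be the centers in $S_i$ that use out-balls, sorted by non-decreasing $d(t_j,u)$. Suppose that we pay for $e$ when peeling the ball of $t_j$. By~\eqref{eq:cut}, the radius lies in $[d(t_j,u),d(t_j,u)+\ell(e))$, which has probability at most $8\ell(e)/\De$. For such a radius, the balls of $t_1,\ldots,t_{j-1}$ also contain $u$. Since $u$ is still in $R$ when $t_j$ is processed, $t_j$ must come first among $t_1,\ldots,t_j$ in the random order, which has probability $1/j$. The radius and the order are independent. As $k\le2^{2^i}$, the probability that we pay for $e$ because of an out-ball is at most
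\[ \frac{8\ell(e)}\De\sum_{j=1}^k\frac1j\le\frac{8\ell(e)}\De\,(1+2^i)\le12\cdot2^i\cdot\frac{\ell(e)}\De . \]
The same bound holds for in-balls, by sorting their centers by $d(v,t_j)$. Multiplying by $w(e)$, summing over $E[R]\subseteq E[X]$, and applying~\eqref{eq:vol} gives the first claim.

For the second claim, we use conditional expectations, as in~\cite{FRT04}. The balls change only at the $O(N^2)$ values $d(a,b)$ with $a,b\in U$, so there are polynomially many radii to consider. Fix a radius and an initial segment of the order, and consider an edge with both endpoints still in $R$. We pay for it later in the iteration if and only if it is cut by the first remaining ball that contains one of its endpoints. The probability of this event is the number of remaining centers whose ball cuts the edge, divided by the number whose ball contains an endpoint (or $0$ if there are none). All conditional expectations can therefore be computed exactly. We choose the radius, and then each successive center, so that the conditional expectation does not increase.
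\end{proof}

From now on, Algorithm~\ref{algo:1} is run with the deterministic choices of Lemma~\ref{lem:ckr}.

\begin{lemma}\label{lem:light}
Every piece $Y$ produced by Algorithm~\ref{algo:1} has $\vol(Y)\le\vol(X)/2$. For every non-empty $K\subseteq Y$ of weak diameter at most $\De/16$, the depth of $Y$ is at most
\[ 96\cdot\frac{\La\vol(X)}\De\cdot\lg\frac2{\vol(K)} . \]
\end{lemma}
\begin{proof}
Suppose that $Y$ is created in iteration $i$ by the center $t$. Then $Y\subseteq B^*(t,\De/4)\cap X$, and this set has volume at most $\vol(X)/2$ because $t$ is light in the direction of $B^*$.

The proper ancestors of $Y$ are earlier values of $R$, and all of them are split in iterations $1,\ldots,i$. By Lemma~\ref{lem:ckr}, the depth of $Y$ is at most
\[ \sum_{j=1}^i24\cdot2^j\cdot\frac{\La\vol(X)}\De\le96\cdot2^{i-1}\cdot\frac{\La\vol(X)}\De . \]
It remains to show that $2^{i-1}\le\lg(2/\vol(K))$. For $i=1$, this holds because $\vol(K)\le1$. For $i>1$, take any $v\in K$. This vertex survived iteration $i-1$, so it is not $(i-1)$-dense by Lemma~\ref{lem:dense}. Since $K\subseteq B(v,\De/16)\cap X$, we get $\vol(K)<\vol(X)/2^{2^{i-1}}\le2^{-2^{i-1}}$.
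\end{proof}

\section{Handling Heavy Vertices}\label{sec:heavy}

Suppose now that $X$ has a heavy vertex $z$. Two balls around $z$ are enough in this case, as in the first case of the heavy-vertex reduction in~\cite{Li25}. For a radius $r\in[\De/4,\De/2]$, peel $B^-(z,r)$ from $X$, and then peel $B^+(z,r)$ from $X\cap B^-(z,r)$. The resulting pieces are the non-empty sets among
\[ X\setminus B^-(z,r),\qquad (X\cap B^-(z,r))\setminus B^+(z,r),\qquad X\cap B(z,r). \]
We use the radius that minimizes the total cost of the two splits. Again there are only polynomially many candidates.

\begin{lemma}\label{lem:heavy}
Each of these pieces has volume at most $\vol(X)/2$ or weak diameter at most $\De$. Each has depth at most $8\La\vol(X)/\De$.
\end{lemma}
\begin{proof}
Since $z$ is heavy and $r\ge\De/4$, each of the two balls contains more than half of the volume of $X$. The first two pieces each avoid one of these balls, so they have less than half of the volume. Any two vertices $u,v$ of the third piece satisfy $d(u,v)\le d(u,z)+d(z,v)\le2r\le\De$.

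If $r$ is uniformly random, then by~\eqref{eq:cut} each of the two balls cuts an edge $e$ with probability at most $4\ell(e)/\De$. By~\eqref{eq:vol}, the expected total cost is at most $8\La\vol(X)/\De$, and the best radius does at least as well.
\end{proof}

\paragraph{Iterating the two procedures.}
We now apply the two procedures repeatedly, keeping the lengths, the volumes, and $\De$ fixed. The next lemma is where we use that only one branch counts toward the depth of a piece.

\begin{lemma}\label{lem:scale}
Given a non-empty $X\subseteq U$ and $\De>0$, we can compute in polynomial time a dissection of $X$ whose pieces have weak diameter at most $\De$, with the following property. For every piece $Y$ and every non-empty $K\subseteq Y$ of weak diameter at most $\De/16$, the depth of $Y$ is at most
\[ 192\cdot\frac{\La\vol(X)}\De\cdot\lg\frac2{\vol(K)} . \]
\end{lemma}
\begin{proof}
Start with the single piece $X$. While some piece $X'$ has weak diameter greater than $\De$, classify its vertices as light or heavy relative to $X'$. Dissect $X'$ by the procedure above if it has a heavy vertex, and by Algorithm~\ref{algo:1} otherwise. By Lemmas~\ref{lem:light} and~\ref{lem:heavy}, each new piece has volume at most $\vol(X')/2$ or weak diameter at most $\De$. In particular, it is a proper subset of $X'$, so there are fewer than $|X|$ steps.

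Let $X=X_0\supset X_1\supset\cdots\supset X_k=Y$ be the successive pieces that contain $Y$. For $j<k$, the set $X_j$ has weak diameter greater than $\De$, so $\vol(X_j)\le2^{-j}\vol(X)$ by induction on $j$. Every $X_{j+1}$ contains $K$, and $\lg(2/\vol(K))\ge1$. By Lemma~\ref{lem:light} or Lemma~\ref{lem:heavy}, the depth of $X_{j+1}$ within the dissection of $X_j$ is therefore at most
\[ 96\cdot\frac{\La\cdot2^{-j}\vol(X)}\De\cdot\lg\frac2{\vol(K)} . \]
Summing over $j$ gives the stated bound.
\end{proof}

\section{From Small Diameter to Small Size}\label{sec:scale}

We obtain the lengths on $G[U]$ from the following program, in which $d$ is the distance under $\ell$:
\begin{equation}\label{eq:lp}
\min_{\ell\ge0}\ \sum_{e\in E[U]}w(e)\ell(e)\qquad\text{subject to}\qquad\sum_{v\in U}\min\{1,\,d(u,v)+d(v,u)\}\ge\frac N3\quad\text{for all }u\in U.
\end{equation}
To write it as a linear program of polynomial size, add variables $\delta(u,v)$ with $\delta(u,u)=0$ and $\delta(u,v')\le\delta(u,v)+\ell(v,v')$ for each edge $(v,v')\in E[U]$. These constraints force $\delta\le d$ and allow $\delta=d$. Then replace each minimum by a variable that is at most $1$ and at most $\delta(u,v)+\delta(v,u)$.

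Let $\ell$ be an optimal solution and $\lambda$ its value. We have $\lambda>0$, because $\ell=0$ is infeasible. Define
\[ \La=2\lambda,\qquad\vol(v)=\frac1{2N}+\frac1{2\lambda}\sum_{e=(v,v')\in E[U]}w(e)\ell(e). \]
These satisfy~\eqref{eq:vol}.

\begin{lemma}\label{lem:lp}
We have $\La\le2s(G)$. Every non-empty $Y\subseteq U$ of weak diameter at most $1/24$ satisfies $|Y|\le\frac34N$ and $\vol(Y)\le\frac78$.
\end{lemma}
\begin{proof}
Let $F\subseteq E[U]$ have cost at most $s(G)$ and leave strongly connected components of at most $\frac23N$ vertices. Give length $1$ to the edges of $F$ and length $0$ to the others. For each $u$, at least $N/3$ vertices $v$ lie outside the component of $u$, and every closed walk through $u$ and such a vertex $v$ uses an edge of $F$. These lengths are thus feasible, and $\lambda\le s(G)$.

For the second claim, the constraint of any $u\in Y$ gives $N/3\le|Y|/12+(N-|Y|)$. Hence $|Y|\le\frac8{11}N\le\frac34N$, and $\vol(Y)\le\frac38+\frac12=\frac78$.
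\end{proof}

\begin{algo}\label{algo:2}
The input is $U$ with the lengths and volumes above. Let $\De_j=16^{-j}/24$ for $j\ge0$.
\begin{enumerate}
\item Dissect $U$ by Lemma~\ref{lem:scale} with parameter $\De_0$, and give its pieces level $1$.
\item While some piece $Y$ is not marked final, let $j$ be its level, and compute a trial dissection of $Y$ by Lemma~\ref{lem:scale} with parameter $\De_j$.
 \begin{enumerate}
 \item If some trial piece $K$ has $\vol(K)\ge\vol(Y)^2$, discard the trial and mark $Y$ final.\label{step:stop}
 \item Otherwise, replace $Y$ by the trial dissection, and give its pieces level $j+1$.\label{step:go}
 \end{enumerate}
\end{enumerate}
\end{algo}

\begin{lemma}\label{lem:phase}
Algorithm~\ref{algo:2} runs in polynomial time. Each final piece $Y$ has $|Y|\le\frac34N$ and depth at most $C\cdot s(G)\lg(N/|Y|)$, where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
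By Lemma~\ref{lem:lp}, a piece of level $1$ has at most $\frac34N$ vertices and volume at most $\frac78$. Step~\ref{step:go} is taken only if every new piece has volume below the square of the volume of its parent. A piece of level $j\ge1$ therefore has volume at most $(7/8)^{2^{j-1}}$. Volumes are at least $1/(2N)$, so there are $O(1+\log\log N)$ levels. The pieces of each level are disjoint, which bounds the running time.

Let $Y$ be a final piece of level $J$, and let $U=X_0\supset X_1\supset\cdots\supset X_J=Y$, where $X_j$ has level $j$ for $j\ge1$. Let $K\subseteq Y$ be the trial piece found in step~\ref{step:stop}. Its weak diameter is at most $\De_J$, which is at most $\De_j/16$ for every $j<J$. We can thus apply Lemma~\ref{lem:scale}, with this same set $K$, to the piece $X_{j+1}$ in the dissection of $X_j$ for each $j<J$. The depth of $Y$ is at most
\[ 192\La\cdot\lg\frac2{\vol(K)}\cdot\sum_{j=0}^{J-1}\frac{\vol(X_j)}{\De_j}\ \le\ 192\La\cdot\lg\frac2{\vol(K)}\cdot24\bigg(1+\sum_{j\ge1}16^j\Big(\frac78\Big)^{2^{j-1}}\bigg). \]
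The last series converges to an absolute constant, and $\La\le2s(G)$. Finally, we have $\vol(K)\ge\vol(Y)^2\ge(|Y|/2N)^2$ and $N/|Y|\ge\frac43$, so
\[ \lg\frac2{\vol(K)}\le3+2\lg\frac N{|Y|}\le10\lg\frac N{|Y|}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show by induction on $|U|$ that every non-empty $U\subseteq V$ can be dissected into singletons with height at most $C\cdot s(G)\lg|U|$. There is nothing to do if $|U|=1$. If $G[U]$ is not strongly connected, split off, on the left, a strongly connected component that no edge of $G[U]$ leaves. This split costs nothing, and we recurse on both sides.

Otherwise, solve~\eqref{eq:lp}, run Algorithm~\ref{algo:2}, and recurse on its final pieces. By Lemma~\ref{lem:phase} and induction, a vertex in the final piece $Y$ ends at depth at most
\[ C\cdot s(G)\lg\frac{|U|}{|Y|}+C\cdot s(G)\lg|Y|=C\cdot s(G)\lg|U| . \]
Every call on a set of two or more vertices partitions it into proper subsets, so there are fewer than $2n$ calls, each taking polynomial time.
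\end{proof}

\section{Approximating the Width Parameters}\label{sec:apps}

We finish by deriving Theorem~\ref{thm:apps}. For each parameter, we check two things: the separator number of a suitable graph is at most a constant times the optimum, and a nested dissection of height $h$ yields a solution of value at most $h$ (or $h+1$ for treedepth).

\paragraph{Cutwidth.}
The \emph{width} of an order $v_1,\ldots,v_n$ of $V$ is $\max_iw(\{v_1,\ldots,v_i\},\{v_{i+1},\ldots,v_n\})$. The \emph{directed cutwidth} $\operatorname{cw}(G)$ is the minimum width of an order. For an undirected graph, this is the usual cutwidth. The following lemma and Theorem~\ref{thm:main} give ratio $O(\log n)$ for both versions.

\begin{lemma}\label{lem:cw}
We have $s(G)\le\operatorname{cw}(G)$. The left-to-right order of the leaves of a nested dissection has width at most the height of the dissection.
\end{lemma}
\begin{proof}
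Given $U$ with $|U|\ge2$, take a prefix of an optimal order that contains exactly $\lfloor|U|/2\rfloor$ vertices of $U$, and delete the edges of $E[U]$ that leave this prefix. They cost at most $\operatorname{cw}(G)$. Every remaining strongly connected component of $G[U]$ lies on one side, so it has at most $\lceil|U|/2\rceil\le\frac23|U|$ vertices.

For the second claim, consider an edge $(v_a,v_b)$ with $a\le i<b$ in the leaf order. The lowest node that contains both endpoints pays for this edge. That node is an interval of the order, so it contains $v_i$. Hence the total cost of all such edges is at most the depth of $\{v_i\}$.
\end{proof}

The remaining parameters count vertices. Given a loopless directed graph $H$ on $n$ vertices, form its \emph{split graph} $G$ as follows. Each vertex $v$ becomes a \emph{unit edge} $(v^-,v^+)$ of cost $1$. Each edge $(u,v)$ becomes an edge $(u^+,v^-)$ of cost $M$, where $M$ is an integer greater than $Cn\lg(2n)$. Deleting all unit edges makes $G$ acyclic, so $s(G)\le n$. The dissection of Theorem~\ref{thm:main} thus has height less than $M$. It follows that it pays only for unit edges, and that all edges of cost $M$ point backward in its leaf order.

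\paragraph{Pathwidth and register sufficiency.}
Given an order of the vertices of $H$, call a vertex \emph{live} at a prefix if it belongs to the prefix and has an out-neighbor outside it. The \emph{vertex separation} of the order is the maximum number of live vertices at any prefix. Its minimum over all orders equals the pathwidth for undirected graphs~\cite{Kin92} and the directed pathwidth for directed graphs~\cite{YC08}. An order gives a path decomposition whose $i$-th bag consists of the $i$-th vertex and the vertices that are live just before it.

In \emph{register sufficiency}~\cite{Set75}, the graph $H$ is acyclic, an edge $(u,v)$ means that computing $v$ requires the value of $u$, and we minimize the vertex separation over \emph{topological} orders. (Also counting the value being computed changes the objective by at most one.) For this problem only, we add to $G$ an edge $(v^-,u^-)$ of cost $M$ for each edge $(u,v)$ of $H$. Deleting the unit edges still makes $G$ acyclic, so the observations above remain valid.

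\begin{lemma}\label{lem:vs}
For either problem, let $k$ be the optimum. Then $s(G)\le k+1$. A nested dissection of $G$ of height $h<M$ yields a feasible order of $H$ with vertex separation at most $h$.
\end{lemma}
\begin{proof}
List the vertices $v^-$ according to an optimal order of $H$. Insert each $u^+$ after the last vertex of $\{u^-\}\cup\{v^-:(u,v)\in E(H)\}$ and before the next vertex of the original list. All edges of cost $M$ now point backward. Consider a non-empty prefix of this order of $G$, and let $v$ be the last vertex of $H$ such that $v^-$ is in the prefix. If the unit edge of a vertex $u\ne v$ leaves the prefix, then $u$ precedes $v$ and has an out-neighbor that is $v$ or comes after $v$. So $u$ is live just before $v$. The order therefore has width at most $k+1$, and $s(G)\le k+1$ by Lemma~\ref{lem:cw}.

Conversely, take the leaf order of the dissection, and order the vertices $v$ of $H$ by the positions of $v^-$. For register sufficiency, this order is topological because the edges $(v^-,u^-)$ point backward. Consider a prefix of the leaf order and an edge $(u,v)$ of $H$ such that the prefix contains $u^-$ but not $v^-$. The edge $(u^+,v^-)$ points backward, so $u^+$ is also outside the prefix. Thus the unit edge of every live vertex leaves the prefix, and there are at most $h$ such edges by Lemma~\ref{lem:cw}.
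\end{proof}

If $k\ge1$, then $s(G)\le2k$, and Theorem~\ref{thm:main} gives ratio $O(\log n)$. The case $k=0$ is solved exactly: it occurs for pathwidth only if $H$ is acyclic, where a reverse topological order is optimal, and for register sufficiency only if $H$ has no edges.

\paragraph{Cycle rank and treedepth.}
An \emph{elimination strategy} for $H$ picks one vertex from each strongly connected component with at least two vertices, deletes it, and recurses on the rest of that component. Its \emph{rank} is the largest number of deletions along a chain of nested components. The \emph{cycle rank} $r(H)$ is the minimum rank of a strategy. For an undirected graph, a strategy of rank $r$ is the same as an elimination forest of height $r+1$, so the treedepth is $r(H)+1$.

\begin{lemma}\label{lem:rank}
The split graph $G$ satisfies $s(G)\le r(H)$. If $H$ is undirected and has treewidth $t$, then also $s(G)\le t+1$. A nested dissection of $G$ of height $h<M$ yields an elimination strategy of rank at most $h$.
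\end{lemma}
\begin{proof}
For a vertex set $Q$ of $H$, let $\widehat Q=\{v^-,v^+:v\in Q\}$. The unit edge of $v$ is the only edge leaving $v^-$ and the only edge entering $v^+$. Hence the vertex sets of size at least two that induce strongly connected subgraphs of $G$ are exactly the sets $\widehat Q$ with $H[Q]$ strongly connected and $|Q|\ge2$. Deleting a vertex of $H$ corresponds to deleting its unit edge. To bound $s(G)$, it therefore suffices to find for each such $Q$ a small vertex set whose deletion from $H$ leaves no strongly connected component with more than $\frac23|Q|$ vertices of $Q$.

Run an optimal strategy for $H$, following only the component that contains more than $\frac23|Q|$ vertices of $Q$, for as long as there is one. Such a component has at least two vertices, so the process ends after at most $r(H)$ deletions. This proves the first claim. The second follows from the fact that, for any vertex set $Q$ in a graph of treewidth $t$, one can delete at most $t+1$ vertices so that each component contains at most half of $Q$~\cite{RS86}.

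For the last claim, we describe the strategy. Given a strongly connected component $Q$ with $|Q|\ge2$, let $Z(Q)$ be the lowest node of the dissection that contains $\widehat Q$. The set $\widehat Q$ meets both children of $Z(Q)$ and induces a strongly connected subgraph, so $Z(Q)$ pays for an edge of $E[\widehat Q]$. This must be the unit edge of some $v\in Q$, and we delete $v$. Along a chain of nested components, the nodes $Z(Q)$ lie on a single root-to-leaf path, and the deleted vertices correspond to distinct unit edges paid for by these nodes. The chain therefore has at most $h$ deletions.
\end{proof}

By Theorem~\ref{thm:main}, we obtain a strategy of rank $O(r(H)\log n)$. For an undirected graph of treewidth $t$, its rank is also $O((t+1)\log n)$. This completes the proof of Theorem~\ref{thm:apps}.

\end{document}
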